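\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\rem}{\noindent{\bf Remark}. }
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\one}{\mathcal{O}(1)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\Om}{\Omega}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Conformal invariance for aperiodic Ising models in $d=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
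\maketitle

\begin{abstract}
We consider the square lattice Ising model with a weak aperiodic modulation of the couplings in both directions. Luck's criterion predicts that the critical behavior is unchanged if the wandering exponent is below $1/2$. We prove a strong form of this prediction when the bound holds for all local patterns. At the critical temperature the Fortuin--Kasteleyn interfaces converge to SLE$_{16/3}$ after a linear change of coordinates, and energy correlations decay as an inverse square. The result covers quasiperiodic, Fibonacci and substitution modulations. The critical temperature is found from a boundary value problem for a renormalization group flow, by the method Dimock used for the fermion mass in QED$_3$.
\end{abstract}

\section{Introduction}

\subsection{overview}

A basic aim of rigorous statistical mechanics is to show that critical behavior does not depend on microscopic detail. For the planar Ising model a great deal is known. Conformal invariance holds on the square lattice \cite{Smi}, \cite{CDHKS}, on isoradial graphs \cite{CS}, and on doubly periodic graphs \cite{Che}. In all these cases an explicit algebraic condition singles out the critical couplings. If the couplings are ordered but not periodic, as in a quasicrystal, there is in general no such condition, and the scaling limit has remained open.

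Luck \cite{Luck}, extending an argument of Harris \cite{Har}, predicted the answer. Suppose the sum of the couplings over $N$ sites deviates from its mean by $N^{\omega}$. At length $R$ this shifts the temperature by $R^{2\omega-2}$, while the critical window has width $R^{-1}$. So the modulation should be irrelevant when the \emph{wandering exponent} $\omega$ is less than $1/2$.

We prove this for modulations of small fixed strength, assuming that the bound on $\omega$ holds for all local patterns and not only for the couplings themselves. The conclusion is Theorem \ref{final}. The transition temperature is analytic in the strength of the modulation. At that temperature, in a suitable coordinate $z=x_1+\zeta x_2$, the Fortuin--Kasteleyn (FK) interfaces converge to SLE$_{16/3}$ and the energy correlation decays as $|z|^{-2}$. We do not treat strong modulations or $\omega\ge 1/2$.

The method is taken from Dimock's work on QED$_3$ \cite{Dim}. The Ising model is a lattice fermion whose mass is the temperature. We apply block averaging transformations, as in \cite{BOS}, \cite{Dim}, with the modulation in the place of the background gauge field. At each step the mass and the velocities are extracted and the remainder contracts. In \cite{Dim} the contraction rests on gauge invariance. Here it rests on Luck's inequality. The bare mass is never computed. It is determined by solving for the mass backwards from large scales and for everything else forwards, as one fixed point problem for the whole trajectory. This gives the asymptotics of the critical propagator, which we then use as a barrier to control Smirnov's observable in rough domains.

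The closest earlier result is that of Gallone and Mastropietro \cite{GM}. They treat weak analytic quasiperiodic modulations with Diophantine frequencies by a renormalization group, and obtain the energy correlations and their exponents. They do not obtain conformal invariance of interfaces, and their hypotheses exclude discontinuous modulations. Layered models, modulated in one direction only, are studied in \cite{Tra}, \cite{HGB}. Chelkak \cite{Che} proves convergence to SLE for s-embeddings with a bounded origami map. To apply this to given couplings one must find the embedding, and Luck's condition does not provide that bound. We do use the formalism of \cite{Che}, a comparison principle given there and due to S.~C.~Park, and the crossing estimate of Mahfouf \cite{Mah}. Our smooth averages are related to \cite{BCFS}, \cite{BGK}, and the matrix $M$ below is a corrector in the sense of homogenization theory \cite{Koz}.

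\subsection{the model}

Let $e_j=i^j$ be the unit vectors of $\Z^2\subset\C$. A \emph{modulation} is a pair $w=(w_0,w_1)$ of bounded real functions on $\Z^2$. For the edge $e=\{x,x+e_j\}$, $j=0,1$, we put
\be
K_e=\beta\big(1+\la w_j(x)\big),\qquad t_e=\tanh K_e,\qquad \sigma_e=\sigma_x\sigma_{x+e_j}.
\ee
Spin configurations $\sigma_x=\pm1$ have weight $\exp(\sum_eK_e\sigma_e)$. For $\la=0$ the critical point is $\tanh\beta=t_c=\sqrt2-1$.

In the FK representation a set of open edges has weight $2^{\#\text{clusters}}\prod_{e\text{ open}}(e^{2K_e}-1)$. We identify faces with their centers. A \emph{corner} is a segment from a vertex to an adjacent face. A \emph{Dobrushin domain} $(\Om,a,b)$ is a simply connected domain bounded by a path of edges (the wired arc), a path of dual edges (the free arc), and two corners $a,b$. Slits are allowed, and their two sides are counted separately. The \emph{interface} $\gamma$ runs from $a$ to $b$ between the open cluster of the wired arc and the dual cluster of the free arc.

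\subsection{the wandering condition}

Let $\tau_yf(x)=f(x+y)$ and $\varphi_R(x)=R^{-2}\varphi(x/R)$.

\begin{defn}\label{luck}
The modulation satisfies \emph{Luck's condition} if there are $0<\eta\le1$, $C_*<\infty$ and normed algebras $(\cF_r,|\cdot|_r)$, $r\geq 0$, of complex functions on $\Z^2$, one of which contains $w_0,w_1$, with the following properties.
\begin{enumerate}
\item $|1|_r=1$, $\ \sup|f|\le|f|_r$, and $|fg|_r\le|f|_r|g|_r$.
\item If $f\in\cF_r$ and $r'\ge r+|y|$, then $\tau_yf\in\cF_{r'}$ and $|\tau_yf|_{r'}\le|f|_r$.
\item Each $f\in\cF_r$ has a mean $\av f\in\C$ such that, for $R\ge1$ and smooth $\varphi$ supported in the unit disc,
\be\label{wander}
\big|\varphi_R*(f-\av f)\big|_{r+R}\le C_*\|\varphi\|_{C^2}\Big(\frac{1+r}{R}\Big)^{1+\eta}|f|_r .
\ee
\end{enumerate}
\end{defn}

By (\ref{wander}) the mean is linear, translation invariant, and bounded by $\sup|f|$. If $w$ takes finitely many values, the natural choice for $\cF_r$ is the functions of the pattern within distance $r$ of $x$, with the supremum norm. Then (\ref{wander}) says that a sum over $N=(R/r)^2$ blocks fluctuates by at most $N^\omega$ with $\omega=(1-\eta)/2<1/2$.

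The following examples are verified in Appendix \ref{A}.
\begin{enumerate}
\item[(a)] \emph{Quasiperiodic.} Let $w_j(x)=W_j(\theta+x_1\alpha_1+x_2\alpha_2)$ with $W_j$ a function on $\R^\nu/\Z^\nu$. Assume $\max_i\mathrm{dist}(n\cdot\alpha_i,\Z)\ge c|n|^{-\kappa}$ for $n\in\Z^\nu\setminus0$, and $\sum_n|n|^{\kappa'}|\hat W_j(n)|<\infty$ for some $\kappa'>\kappa$.
\item[(b)] \emph{Fibonacci.} Take two Sturmian sequences with badly approximable slopes, for instance two Fibonacci sequences. Let $w(x)$ be any function of the letters of the first near $x_1$ and the letters of the second near $x_2$.
\item[(c)] \emph{Substitution.} Take a configuration generated by a primitive substitution of $q\times q$ blocks for letters, and let $w$ be any local function of it. Consider the substitution matrix on collared letters, that is, letters together with their eight neighbors. Assume its eigenvalues other than $q^2$ have modulus less than $q$. (If all the blocks have the same outer frame, its nonzero eigenvalues are those of the ordinary substitution matrix.)
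\end{enumerate}

\subsection{the fermionic model}

Let $u_j(x)$ be a field on $\Z^2$ with $j\in\Z$ and $u_{j+4}=-u_j$, so that it has four components. Put $(Uu)_j=u_{j+1}$ and $V=(1-U)(1+U)^{-1}=-U+U^2-U^3$. Define the real antisymmetric operator
\be\label{D}
(Du)_j(x)=(Vu(x))_j+t_{\{x,x+e_j\}}\,u_{j+2}(x+e_j).
\ee
This is the quadratic form of the usual Grassmann representation \cite{Sam}. Its restriction to a box $\Lambda$ satisfies
\be\label{pf}
|\mathrm{Pf}\,D_\Lambda|=\sum_{\text{even subgraphs of }\Lambda}\ \prod_et_e .
\ee

For constant $t_e=t$ the symbol has determinant $(1+t^2)^2-2t(1-t^2)(\cos p_1+\cos p_2)$. At $t_c$ this vanishes only at $p=0$. There the symbol is $V+t_cU^2$, and its kernel is spanned by $v_j=\frac12e^{i\pi j/4}$ and $\bar v$. Let $\Pi:\R^4\to\R^2$ be the orthogonal projection on the kernel, written in a real orthonormal basis. Put $J=\Pi U^2\Pi^T$, so $J^T=-J$ and $J^2=-1$. Then
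\be\label{dirac}
\Pi D(p)\Pi^T=iA_*\cdot p+(t-t_c)J+O(|p|^2+|t-t_c|^2),
\ee
where $A_*$ is a pair of real symmetric matrices. The bilinear form $A_*\cdot p$ equals $\frac i2t_c(p_1+ip_2)$ on $(v,v)$ and vanishes on $(\bar v,v)$. Hence
\be\label{det}
\det(A_*\cdot p)=-\tfrac14t_c^2|p|^2 .
\ee

\noindent\textbf{Conventions}:
\begin{itemize}
\item We choose in turn a large integer $L$, a small $\de>0$, a large integer $R_0$, and a small bound on $|\la|$.
\item Constants $\one$ depend at most on the modulation. Constants $C,c$ may depend on $L$, but never on the step $k$ or on the position in the lattice. In a product $C\de$ the constant is also independent of $\de$ and $R_0$.
\end{itemize}

\section{RG transformation for fermions}

\subsection{block averages}

Fix a smooth even function $0\le\chi\le1$ on $\R^2$, equal to $1$ for $|P|\le1$ and to $0$ for $|P|\ge2$. Let $R_k=R_0L^k$. The average $Q_k$ over blocks of size $R_k$ is the convolution on $\Z^2$ with symbol $\chi(R_kp)$. It satisfies $Q_kQ_{k+1}=Q_{k+1}$. We do not restrict the averaged field to a sublattice, since a sublattice could resonate with the modulation.

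\subsection{the transformation}

The propagator for fluctuations below the scale $R_k$, the minimizer, and the block covariance are
\be
S_k=\big(D+R_k^{-1}\Pi^TJQ_k^2\Pi\big)^{-1},\qquad \cH_k=R_k^{-1}S_k\Pi^TQ_k,\qquad G_k=Q_k\Pi\cH_k .
\ee
Both $S_k$ and $G_k$ are antisymmetric. Put $B_k=J(1-L^{-1}Q_{k+1}^2)$.

\begin{lem}\label{rec}
Suppose $S_k$ exists and $1-B_kG_k$ is invertible. Let
\[
T_k=L^{-1}(1-B_kG_k)^{-1}Q_{k+1},\qquad \Gamma_k=(1-B_kG_k)^{-1}B_k .
\]
Then $S_{k+1}$ exists and
\be\label{step}
G_{k+1}=Q_{k+1}G_kT_k,\qquad \cH_{k+1}=\cH_kT_k,\qquad S_{k+1}=S_k-R_k\cH_k\Gamma_k\cH_k^T .
\ee
\end{lem}

\pr The operator to be inverted at step $k+1$ is $S_k^{-1}-R_k^{-1}\Pi^TQ_kB_kQ_k\Pi$. Multiplication shows that its inverse is $S_k+\cH_k\Gamma_kQ_k\Pi S_k$. Since $Q_k\Pi S_k=-R_k\cH_k^T$, this is the third formula. Multiply on the right by $R_{k+1}^{-1}\Pi^TQ_kQ_{k+1}$ and use $1+\Gamma_kG_k=(1-B_kG_k)^{-1}$ to get the second. The first follows from the second. \qed

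\subsection{free flow}

Let $m\in\C$, let $A$ be a pair of complex symmetric $2\times2$ matrices, and put $d(P)=iA\cdot P+mJ$. We have $\det(d+J\chi^2)=-\det(A\cdot P)+(m+\chi^2)^2$. By (\ref{det}) there is an absolute $c_0>0$ such that
\be\label{ell}
|(d+J\chi^2)^{-1}|\le\one(1+|P|)^{-1}\qquad\text{if }\ |m|,\ |A-A_*|\le c_0 .
\ee
Let $G^0_k(m,A)$ be the convolution with symbol $\chi^2(d+J\chi^2)^{-1}$ at $P=R_kp$. It is antisymmetric.

Suppose also $|Lm|\le c_0$, and write $P'=LP$ and $d'=iA\cdot P'+LmJ$. Then $1-B_kG_k^0$ has symbol
\be\label{free1}
L^{-1}\big(d'+J\chi(P')^2\big)\big(d+J\chi(P)^2\big)^{-1},
\ee
which is invertible and equals $1$ for $|P|\ge2$. The corresponding operator $T_k^0$ has symbol
\be\label{free2}
(L^{-1}d'+J)\,\chi(P')\,\big(d'+J\chi(P')^2\big)^{-1}.
\ee
So the first formula in (\ref{step}) sends $G_k^0(m,A)$ to $G_{k+1}^0(Lm,A)$. The mass is relevant and $A$ is marginal.

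\section{Local operators}

\subsection{norms}

Write an operator as $K=\sum_yK_y\tau_y$, where the $K_y$ are matrix valued functions. We call $K$ a \emph{piece of size $r$} if $K_y=0$ for $|y|>r$ and all entries of the $K_y$ lie in $\cF_r$. Then $|K|_r$ denotes the sum of the norms of all these entries. Define
\be
\|K\|_k=\inf\ \sum_n(1+r_n/R_k)^3\,|K^n|_{r_n},
\ee
the infimum being over all expansions $K=\sum_nK^n$ into pieces of sizes $r_n$. The operators of finite norm form a Banach space $\cK_k$. Sizes add under products, so $\|KK'\|_k\le\|K\|_k\|K'\|_k$. Transposition at most doubles the size, so it is bounded. Also $\|K\|_{k+1}\le\|K\|_k$.

The norm dominates the row norm
\be
[K]_k=\sup_x\sum_y(1+|x-y|/R_k)^3\,|K(x,y)|,
\ee
which is also submultiplicative. A convolution with symbol $\phi(R_kp)$, where $\phi$ is supported in $|P|\le16$, has $\|\cdot\|_k\le\one\|\phi\|_{C^6}$. Thus (\ref{free1}) and (\ref{free2}) give
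\be\label{free3}
\|(1-B_kG^0_k)^{-1}\|_k\le C,\qquad \|T_k^0\|_{k+1}\le\one .
\ee

\subsection{normalization}

The mean of $K$ is the convolution $\av K=\sum_y\av{K_y}\tau_y$. Taking the mean does not increase the norm, and it commutes with transposition and with multiplication by convolutions.

\begin{defn}
An operator $E\in\cK_k$ is \emph{normalized} if it is antisymmetric and the symbol of $\av E$ vanishes at $p=0$ together with its gradient.
\end{defn}

\begin{lem}\label{extract}
Let $G=G_k^0(m,A)+E+F$, where $|m|,|A-A_*|\le c_0/2$, $E$ is normalized, and $F$ is antisymmetric with $\|F\|_k$ small. Then $G=G^0_k(m',A')+E'$ with $E'$ normalized and
\[
|m'-m|+|A'-A|+\|E'-E\|_k\le\one\|F\|_k .
\]
The new data are analytic in the old, and real if the old are real.
\end{lem}

\pr Near $P=0$ the symbol of $G^0_k(m,A)$ has inverse $(1+m)J+iA\cdot P$. The inverse $\phi(P)$ of the symbol of $\av G$ satisfies $\phi(-P)^T=-\phi(P)$. So $\phi(0)$ is an antisymmetric $2\times2$ matrix and $\nabla\phi(0)$ is symmetric. Define $m',A'$ by $\phi(P)=(1+m')J+iA'\cdot P+O(|P|^2)$. Then $E'=G-G^0_k(m',A')$ is normalized. These Taylor coefficients do not involve $E$, and $F$ changes them by $\one\|F\|_k$. \qed

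\subsection{improved scaling}

The next lemma is where Luck's inequality enters. Let $Q'$ have symbol $\chi(R_{k+1}p/2)$, so that $Q'Q_{k+1}=Q_{k+1}$.

\begin{lem}\label{scal}
If $E$ is normalized then $\|Q'EQ'\|_{k+1}\le\one L^{-1-\eta}\|E\|_k$.
\end{lem}

\pr Write $R=R_k$ and $R'=R_{k+1}$. We treat $\av E$ and $E-\av E$ separately. By normalization $\av EQ'$ has symbol
\[
\sum_y\av{E_y}\,(e^{ip\cdot y}-1-ip\cdot y)\,\chi(R'p/2).
\]
The factor multiplying $\av{E_y}$ has $\|\cdot\|_{k+1}$ at most $\one\big((|y|/R')^2+(|y|/R')^3\big)\le\one L^{-2}(1+|y|/R)^3$. So $\av E$ contributes at most $\one L^{-2}\|E\|_k$.

For $E-\av E$ it is enough to show that, for $f\in\cF_r$ with $\av f=0$ and $|y|\le r$,
\be\label{enough}
\|Q'f\tau_yQ'\|_{k+1}\le\one L^{-1-\eta}(1+r/R)^3|f|_r .
\ee
If $r>R'$ this follows from $(1+r/R')^3\le8L^{-3}(1+r/R)^3$.

If $r\le R'$, then $\tau_y$ has norm $\one$ and commutes with $Q'$, so we may drop it. Let $Q''$ have symbol $\chi(R'p/8)$. This equals one at every difference of two momenta in the support of the symbol of $Q'$. Hence $Q'fQ'=Q'(Q''f)Q'$. The kernel of $Q''$ is $\varphi_{R'}$ for a fixed Schwartz function $\varphi$. By a partition of unity $\varphi=\sum_{n\in\Z^2}\varphi^n(\cdot-n)$, with $\varphi^n$ supported in the unit disc and $\|\varphi^n\|_{C^2}$ rapidly decreasing. The $n$th term of $Q''f$ is a translate of $\varphi^n_{R'}*f$ by $nR'$, and has size at most $(2+|n|)R'$. By (\ref{wander}) the multiplication operator $Q''f$ satisfies
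\[
\|Q''f\|_{k+1}\le\one\Big(\frac{1+r}{R'}\Big)^{1+\eta}|f|_r\le\one L^{-1-\eta}(1+r/R)^2|f|_r .
\]
This gives (\ref{enough}). \qed

\section{The main theorem}

\subsection{the first step}

Introduce the bare mass $s$ by $\tanh\beta=t_c+s/R_0$. For now $s$ and $\la$ are complex.

\begin{lem}\label{first}
Let $\epsilon>0$ be small. For $R_0$ large, then $|\la|$ small, and $|s|<c_0/2$, the operator $S_0$ exists in $\cK_0$. We have $G_0=G_0^0(m_0,A_0)+E_0$ with $E_0$ normalized and
\be\label{init}
m_0=s+\mu_{-1}(s),\qquad A_0=A_*+\alpha_{-1}(s),\qquad E_0=\cE_{-1}(s).
\ee
Here $\mu_{-1},\alpha_{-1},\cE_{-1}$ are analytic in $(s,\la)$, real for real arguments, and bounded by $\epsilon$. Moreover $\cH_0$ is within $\epsilon$ of the convolution with symbol $\Pi^T\chi\,(iA_*\cdot P+sJ+J\chi^2)^{-1}$.
\end{lem}

\pr First let $\la=0$. Away from a neighborhood of $p=0$ the symbol to be inverted is a small perturbation of the critical symbol, which is invertible there. Near $p=0$ eliminate the two components orthogonal to the kernel. By (\ref{dirac}) the Schur complement is
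\[
R_0^{-1}\Big(iA_*\cdot P+sJ+J\chi(P)^2+O\big((1+|P|^2)/R_0\big)\Big),\qquad P=R_0p .
\]
It is invertible by (\ref{ell}). So $S_0$ has a smooth symbol and lies in $\cK_0$. For $|P|\le2$ the error term is $O(1/R_0)$ with all its derivatives. Thus $G_0$ is within $O(1/R_0)$ of $G^0_0(s,A_*)$, and $\cH_0$ is within $O(1/R_0)$ of the stated convolution.

Now fix $R_0$. The operator $D$ is analytic in $(s,\la)$ with values in $\cK_0$, so a Neumann series handles small $\la$. Finally apply Lemma \ref{extract}. \qed

\subsection{the theorem}

\begin{thm}\label{main}
There is $\de_0>0$, depending on $L$, such that the following holds for all $k$. Suppose $G_k=G^0_k(m_k,A_k)+E_k$ with $E_k$ normalized and $|m_k|,|A_k-A_*|,\|E_k\|_k<\de_0$. Then $\|(1-B_kG_k)^{-1}\|_k\le C$. The operator $G_{k+1}$ given by (\ref{step}) has a representation of the same kind, with
\be\label{flow}
m_{k+1}=Lm_k+\mu_k,\qquad A_{k+1}=A_k+\alpha_k,\qquad E_{k+1}=\cL_kE_k+\cE_k
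\ee
and
\be\label{bounds}
\|\cL_kE_k\|_{k+1}\le\one L^{-\eta}\|E_k\|_k,\qquad |\mu_k|+|\alpha_k|+\|\cE_k\|_{k+1}\le C\|E_k\|_k^2 .
\ee
All these quantities are analytic in $(m_k,A_k,E_k)$, and real for real arguments.
\end{thm}

\rem The antisymmetric $2\times2$ matrices form a line, so there is only one relevant parameter. This is why adjusting the temperature suffices even though the modulation has no lattice symmetry.

\subsection{proof of the theorem}

Take $\de_0\le c_0/2L$. By (\ref{free3}) the Neumann series for $(1-B_kG_k)^{-1}$ in powers of $E_k$ converges if $\de_0$ is small. The derivative of $G\mapsto G(1-BG)^{-1}$ in the direction $E$ is $(1-GB)^{-1}E(1-BG)^{-1}$. Since $(1-BG)^T=1-GB$, we get
\[
G_{k+1}=G^0_{k+1}(Lm_k,A_k)+\cL_kE_k+F,\qquad \cL_kE=L\,(T_k^0)^TE\,T_k^0 ,
\]
where $F$ is antisymmetric and $\|F\|_{k+1}\le\|F\|_k\le C\|E_k\|_k^2$.

The operator $\cL_kE_k$ is normalized because $T^0_k$ is a convolution. We have $T_k^0=Q'T_k^0$, so (\ref{free3}) and Lemma \ref{scal} give the first bound in (\ref{bounds}). Lemma \ref{extract} at scale $k+1$ gives (\ref{flow}) and the second bound. \qed

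\section{The flow}

\subsection{the critical trajectory}

The equations (\ref{init}), (\ref{flow}) contain the free parameter $s$. We fix it by requiring $m_k\to0$. Put $\rho=L^{-\eta/2}$. For sequences $\xi=\big(s,(m_k,A_k-A_*,E_k)_{k\ge0}\big)$ with each $E_k$ normalized, let
\[
\|\xi\|=\sup_k\ \max\big\{|s|,\ \rho^{-k}|m_k|,\ |A_k-A_*|,\ \rho^{-k}\|E_k\|_k\big\}.
\]

\begin{thm}\label{traj}
For small $\la$ the equations (\ref{init}), (\ref{flow}) have a unique solution with $\|\xi\|\le\de/2$. It is analytic in $\la$ and real for real $\la$. The limit $A=\lim A_k$ exists and $|A_k-A|\le C\de\rho^k$. At $\la=0$ we have $s=0$ and $A=A_*$.
\end{thm}

\pr Define a map $\xi\mapsto\xi'$ by
\be
\begin{aligned}
m_k'&=-\sum_{j\ge k}L^{k-j-1}\mu_j, & s'&=m_0'-\mu_{-1}(s), & A_k'&=A_*+\sum_{j=-1}^{k-1}\alpha_j,\\
E_0'&=\cE_{-1}(s), & E'_{k+1}&=\cL_kE_k+\cE_k, &&
\end{aligned}
\ee
with the right sides evaluated on $\xi$. Its fixed points in the ball $\|\xi\|<\de$ are exactly the solutions in that ball.

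Let $\|\xi\|<\de$. By (\ref{bounds}) we have $|m'_k|\le C\de^2\rho^{2k}$, and $|s'|$ and $|A'_k-A_*|$ are at most $\epsilon+C\de^2$. Also $\|E'_0\|_0\le\epsilon$ and
\[
\|E'_{k+1}\|_{k+1}\le\big(\one L^{-\eta/2}+C\de\big)\de\rho^{k+1}.
\]
Take $L$ large, $\de$ small, and $\epsilon=\de/20$ in Lemma \ref{first}. Then the map sends the complex ball of radius $\de$ analytically into the ball of radius $\de/10$. By Cauchy's estimate it has Lipschitz constant at most $1/5$ on the ball of radius $\de/2$. So it has a unique fixed point there. The iterates of $0$ are analytic in $\la$ and real for real $\la$, and hence so is their limit. The bound on $A_k-A$ follows from (\ref{bounds}).

At $\la=s=0$ the Schur complement in Lemma \ref{first} gives $\mu_{-1}=\alpha_{-1}=0$. If $E_k$ is a normalized convolution, then so is $F$ in the proof of Theorem \ref{main}, and $\mu_k=\alpha_k=0$. So all the iterates have $s=0$ and $A_k=A_*$. \qed

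\bigskip
From now on $\la$ is real. We define $\beta_c$ by $\tanh\beta_c=t_c+s/R_0$ with this $s$, and take $\beta=\beta_c$ unless otherwise stated.

\subsection{the propagator}

Let $g(x)$ be the function on $\R^2$ with Fourier transform $(iA\cdot p)^{-1}$. It is a real symmetric matrix, odd and homogeneous of degree $-1$.

\begin{thm}\label{prop}
There is a real $4\times2$ matrix function $M$ with $DM=0$ and $\sup|M-\Pi^T|\le C\de$. Its entries are uniform limits of functions in $\bigcup_r\cF_r$. The kernels $S_k$ converge pointwise to a kernel $S$ with $DS=SD=1$, and
\be\label{asym}
S(x,y)=M(x)\,g(x-y)\,M(y)^T+O\big(|x-y|^{-1-\eta/4}\big)
\ee
uniformly in $x\neq y$.
\end{thm}

\pr Let $\bar T_k,\bar\Gamma_k$ be the operators of Lemma \ref{rec} for $G_k^0(0,A)$. Let $\bar\cH_k$ have symbol $\chi(iA\cdot P+J\chi^2)^{-1}$ at $P=R_kp$. By (\ref{free2}) we have $\bar\cH_k\bar T_k=\bar\cH_{k+1}$. On constants $\bar T_k$ acts as $1$ and $\bar\cH_k$ acts as $J^{-1}$. Theorems \ref{main} and \ref{traj} and Cauchy's estimate give
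\be\label{close}
\|T_k-\bar T_k\|_k+\|\Gamma_k-\bar\Gamma_k\|_k\le C\de\rho^k .
\ee
In particular $\|T_k\|_{k+1}\le c_1=\one$, so $\|\cH_k\|_k\le\one c_1^k$. Take $L$ so large that $c_1\rho\le\rho_1\equiv L^{-\eta/4}$.

Let $M_k$ be the function obtained by applying $\cH_k$ to the constant matrix $J$. Lemma \ref{first} gives $|M_0-\Pi^T|\le C\de$. Also $M_{k+1}-M_k=\cH_k(T_k-\bar T_k)J$ is bounded by $C\de\rho_1^k$. So $M_k$ converges uniformly to a function $M$ of the stated kind. The definition of $S_k$ gives $DM_k=R_k^{-1}\Pi^TJ(1-Q_k^2\Pi M_k)$. Hence $DM=0$.

The operator $F_k=\cH_k-M_k\bar\cH_k$ annihilates constants and satisfies
\[
F_{k+1}=F_k\bar T_k+\cH_k(T_k-\bar T_k)-(M_{k+1}-M_k)\bar\cH_{k+1}.
\]
The first term has kernel $\sum_{x'}F_k(x,x')\big(\bar T_k(x',y)-\bar T_k(x,y)\big)$. The kernel of $\bar T_k$ is smooth on the scale $R_{k+1}$, so $[F_k\bar T_k]_{k+1}\le\one L^{-1}[F_k]_k$. By induction $[F_k]_k\le C\rho_1^k$, and therefore
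\be\label{Hk}
[\cH_k-M\bar\cH_k]_k\le C\rho_1^k .
\ee
Both operators in (\ref{Hk}) are unchanged on multiplying on the right by the convolution with symbol $\chi(R_kp/2)$. For such an operator $K$ we have
\[
|K(x,y)|\le C[K]_k\,R_k^{-2}(1+|x-y|/R_k)^{-3}.
\]

Let $\bar S_k(p)=(iA\cdot p+R_k^{-1}J\chi(R_kp)^2)^{-1}$. The computation of Lemma \ref{rec} shows that $\bar S_{k+1}-\bar S_k$ is the symbol of $-R_k\bar\cH_k\bar\Gamma_k\bar\cH_k^T$. Call its kernel $g_k$. From (\ref{step}), (\ref{close}) and (\ref{Hk}),
\[
\big|(S_{k+1}-S_k)(x,y)-M(x)g_k(x-y)M(y)^T\big|\le C\rho_1^kR_k^{-1}(1+|x-y|/R_k)^{-3},
\]
and $|g_k|\le CR_k^{-1}$. So the $S_k$ are uniformly bounded and converge. The errors sum to $O(|x-y|^{-1-\eta/4})$, and $S_0(x,y)=O(|x-y|^{-3})$. The kernel $\sum_kg_k$ has the compactly supported symbol $(iA\cdot p)^{-1}-\bar S_0(p)$. As $\bar S_0$ is a smooth symbol of order $-1$ on $\R^2$, this kernel differs from $g$ by a function that decreases rapidly at infinity. This proves (\ref{asym}).

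Finally, the kernels of $DS_k-1$ and $S_kD-1$ are $O(R_k^{-1})$. \qed

\section{The scaling limit}

\subsection{the result}

By (\ref{det}) the form $\det(A\cdot p)$ is negative definite. Writing $A\cdot p=A^1p_1+A^2p_2$, it follows that $(A^1)^{-1}A^2$ has an eigenvalue $-1/\zeta$ with $\mathrm{Im}\,\zeta>0$. A left eigenvector is a real linear bijection $\ell:\R^2\to\C$. A function $\psi$ solves $A\cdot\nabla\psi=0$ exactly when $\ell\psi$ is holomorphic in
\be
z(x)=x_1+\zeta x_2 .
\ee
By Theorem \ref{traj}, $\beta_c$ and $\zeta$ are analytic in $\la$. At $\la=0$ we have $\tanh\beta_c=t_c$ and $\zeta=i$.

\begin{thm}\label{final}
Let $w$ satisfy Luck's condition and let $|\la|$ be sufficiently small.
\begin{enumerate}
\item The spontaneous magnetization is positive if and only if $\beta>\beta_c$.
\item Let $\beta=\beta_c$ and $N\to\infty$. Let $(\Om_N,a_N,b_N)$ be Dobrushin domains whose two arcs, scaled by $1/N$, converge uniformly as curves to those of a Jordan domain $(\Om,a,b)$ with $a\ne b$. Let $\gamma_N$ be the interfaces. Then $z(\gamma_N)/N$ converges in law, uniformly up to reparametrization, to chordal SLE$_{16/3}$ in $z(\Om)$ from $z(a)$ to $z(b)$.
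\item At $\beta_c$ there are numbers $c\le c_e\le C$ such that in infinite volume, for edges $e\ni x$ and $e'\ni x'$,
\[
\mathrm{Cov}(\sigma_e,\sigma_{e'})=\frac{c_e\,c_{e'}}{|z(x-x')|^2}+O\big(|x-x'|^{-2-\eta/4}\big).
\]
\end{enumerate}
\end{thm}

For the rest of the section we draw the lattice in the $z$ plane.

\subsection{spinors}

We pass to the corner variables of \cite{KC}, \cite{Che}. For $j\in\Z+\frac12$ the pair $(x,j)$ denotes the corner at $x$ between $e_{j-1/2}$ and $e_{j+1/2}$. Taking $j$ modulo $8$ gives a double cover of the set of corners. On it, $(x,j)$ is adjacent to $(x,j\pm1)$ and to $(x+e_{j\mp1/2},j\pm1)$. A \emph{spinor} is a function with $X_{j+4}(x)=-X_j(x)$. It changes sign on a circuit around any vertex or face.

The formula $u_j=X_{j-1/2}+X_{j+1/2}$ is a bijection between spinors and fields, and $(Vu)_j=X_{j-1/2}-X_{j+1/2}$. For the edge $e=\{x,x'\}$ with $x'=x+e_j$, put $t_e=\tan(\theta/2)$ and
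\[
X^1=X_{j-1/2}(x),\quad X^2=X_{j+1/2}(x),\quad X^3=X_{j+3/2}(x'),\quad X^4=X_{j+5/2}(x').
\]
The two components of $Du=0$ belonging to $e$ are $X^2-X^1=t_e(X^3+X^4)$ and $X^3-X^4=t_e(X^1+X^2)$. Equivalently
\be\label{propeq}
X^2=X^1\cos\theta+X^3\sin\theta,\qquad X^4=X^3\cos\theta-X^1\sin\theta .
\ee

Call vertices, faces and midpoints of edges \emph{sites}. A vertex and a face are neighbors if they form a corner. The neighbors of the midpoint $e$ are $x,x'$ and the faces $f_+,f_-$ to its left and right. For a real solution of (\ref{propeq}) on a simply connected region define $H=H_X$, up to a constant, by
\be\label{H}
\begin{aligned}
H(e)-H(x)&=X^1X^2\cos\theta, & H(f_+)-H(e)&=X^2X^3\sin\theta,\\
H(e)-H(x')&=X^3X^4\cos\theta, & H(f_-)-H(e)&=-X^4X^1\sin\theta .
\end{aligned}
\ee
By (\ref{propeq}), the increment from a vertex to a neighboring face is the square of $X$ at that corner. So the definitions for different edges agree. Each right side in (\ref{H}) is a positive multiple of the product of two values adjacent on the cover. Also, by (\ref{propeq}),
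\be\label{convex}
2H(e)=\big(H(x)+H(x')\big)\sin^2\theta+\big(H(f_+)+H(f_-)\big)\cos^2\theta .
\ee
In a Dobrushin domain (\ref{propeq}) is imposed only at interior midpoints. At a midpoint on the boundary we define $H$ from its neighbor on the inner side, by (\ref{H}) with the trigonometric factor replaced by $1$.

The following is Park's comparison principle \cite{Che}. We give the proof for our boundary convention.

\begin{lem}\label{comp}
Let $\Lambda$ be a finite set of interior sites and $\partial\Lambda$ the set of its neighbors outside $\Lambda$. Let $X,Y$ be solutions on simply connected regions containing these sites. Then the maximum and minimum of $H_X-H_Y$ over $\Lambda\cup\partial\Lambda$ are attained on $\partial\Lambda$.
\end{lem}

\pr Choose a combination $Z$ of the columns of $M$ whose spinor vanishes at none of the corners involved. For all but finitely many $\epsilon$, the function $H_X-H_{Y+\epsilon Z}$ takes distinct values at any site of $\Lambda$ and any neighbor of it. By continuity it therefore suffices to exclude strict local extrema.

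At a midpoint they are excluded by (\ref{convex}). Suppose there is a strict minimum at a vertex. Then $|X|>|Y|$ at its four corners, and $X(c)X(c')>Y(c)Y(c')$ for adjacent corners $c,c'$ around it. Hence $X(c)X(c')>0$. So $X$ keeps its sign around the vertex, which is impossible for a spinor. Maxima and faces are treated in the same way, exchanging $X$ and $Y$ as needed. \qed

\subsection{holomorphic limits}

Let $N\to\infty$ along some sequence, let $x_N$ be any vertices, and let $O\subset\C$ be open. We say that fields $u_N$ \emph{have the limit} $f:O\to\C$ if
\[
u_N(x)-M(x)\,\ell^{-1}f\big(z(x-x_N)/N\big)\to0
\]
uniformly for $z(x-x_N)/N$ in compact subsets of $O$.

The matrix $g$ is the adjugate of $A\cdot\nabla$ applied to the fundamental solution of $\det(A\cdot\nabla)$, which is a multiple of $\log|z|$. Also $\ell g\xi$ is holomorphic away from the origin and homogeneous of degree $-1$. Thus
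\be\label{g}
\det g(x)=-c\,|z(x)|^{-2},\qquad \ell\big(g(x)\xi\big)=\ell'(\xi)/z(x),
\ee
with $c>0$ and $\ell':\R^2\to\C$ a real linear bijection.

\begin{lem}\label{holo}
After multiplying $\ell$ by a suitable complex constant, the following hold.
\begin{enumerate}
\item For any $\alpha,z_0\in\C$, the function $\alpha/(z-z_0)$ on $\C\setminus\{z_0\}$ is a limit of solutions of $Du=0$.
\item Solutions which are locally uniformly bounded on $O$ have a subsequence with a holomorphic limit.
\item If solutions have the limit $f$ on a simply connected $O$, then $H/N\to\mathrm{Im}\int f^2dz$ locally uniformly, up to additive constants.
\end{enumerate}
\end{lem}

\pr (1.) Let $y_N$ be a vertex nearest to the pole and take $u_N=NS(\cdot,y_N)\xi_N$. The matrix $M(y_N)^T$ has a bounded right inverse, so we can choose bounded $\xi_N$ with $\ell'(M(y_N)^T\xi_N)=\alpha$. Now use (\ref{asym}) and (\ref{g}).

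(2.) Let $\psi$ be a smooth cutoff on the scale $N$, equal to one near a given compact set and supported in $O$. Then
\be\label{cauchy}
\psi u_N=S\,[D,\psi]u_N .
\ee
The source $[D,\psi]u_N$ has $\ell^1$ norm $O(N)$, and its support is at distance $cN$ from the compact set. By (\ref{asym}) and (\ref{g}), on that set $u_N=M\ell^{-1}f_N+O(N^{-\eta/4})$ with $f_N$ holomorphic and uniformly bounded. Apply Montel's theorem.

(3.) The functions $H/N$ are locally equi-Lipschitz in $z/N$. Up to $o(1)$, the increment of $H$ along a lattice edge is a real quadratic form in $f$. Its coefficients are quadratic in $M$ and a translate of $M$. They are uniform limits of elements of $\bigcup\cF_r$, so by (\ref{wander}) their smooth averages converge uniformly to constants. Hence every limit $h$ of $H/N$ satisfies
\[
dh=\mathrm{Re}\big[(\alpha_1f^2+\alpha_2\bar f^2+\alpha_3|f|^2)\,dz\big],
\]
with constants $\alpha_i$ that do not depend on the sequence. Since $dh$ is closed, $(2\alpha_2\bar f+\alpha_3f)\overline{f'}$ is real. By (1.), a sum of two poles realizes any values of $f$ and $f'$ at a given point. Therefore $\alpha_2=\alpha_3=0$.

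If $M$ were equal to $\Pi^T$, the horizontal increment would be $(X_{1/2})^2-(X_{3/2})^2$ with $X_j=\mathrm{Re}(\alpha e^{i\pi j/4})$. This is a nonzero form in $\alpha$. Since $|M-\Pi^T|\le C\de$, we conclude that $\alpha_1\ne0$. Rescale $\ell$ so that $\alpha_1=-i$. \qed

\subsection{the observable}

Let $(\Om,a,b)$ be a Dobrushin domain, and fix a lift of $b$ to the double cover. The interface crosses a sequence of adjacent corners, so it has a unique lift ending there. Let $X_\Om(c)$ be the probability that this lift contains $c$, minus the probability that it contains the other copy of $c$. This is Smirnov's observable. We use the following facts, which hold for arbitrary positive couplings; see \cite{Smi}, \cite{CS} and, for general weights, \cite{Che}.
\begin{itemize}
\item $X_\Om$ satisfies (\ref{propeq}) at all interior midpoints.
\item $H=H_{X_\Om}$ can be normalized to be $0$ on the wired arc and $1$ on the free arc.
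\item As $\gamma$ is explored from $a$, the observable of the slit domain at a fixed corner is a martingale until that corner is reached or disconnected from $b$.
\end{itemize}
Lemma \ref{comp} with $Y=0$ gives $0\le H\le1$. The main point is that the boundary values survive in the limit, however rough the boundary is.

\begin{lem}\label{beur}
There are $C,\alpha>0$ with the following property. Let $x$ be an interior site, and suppose the component of $\Om\cap B(x,R)$ containing $x$ does not touch the free arc. Then
\[
H(x)\le C\Big(\frac{1+\mathrm{dist}(x,\partial\Om)}{R}\Big)^{\alpha}.
\]
The same holds for $1-H$ with the two arcs exchanged.
\end{lem}

\pr We prove the following one-step bound. Let $r\geq\mathrm{dist}(x,\partial\Om)$ be large, and suppose the component of $\Om\cap B(x,10r)$ containing $x$ does not touch the free arc. If $H_*$ is the maximum of $H$ on that component, then
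\be\label{onestep}
H(x)\le(1-c)H_* .
\ee
Applied at all sites of the component of $x$ in $\Om\cap B(x,r)$, this shows that the maximum over that component is at most $1-c$ times the corresponding maximum for radius $21r$. Iteration gives the lemma.

We may assume $H_*>0$. Put $v=1-H/H_*$ and $r'=r/1000$. Let $0<\epsilon\le1$. Let $y\in B(x,6r)$ be an interior site of the component with $v(y)<\epsilon/7$, and let $z_0$ be any point at distance $r'$ from $y$. We claim that $y$ is joined in $\Om\cap B(z_0,3r')$ to an interior site $y'$ with
\be\label{move}
|y'-z_0|\le r'/2,\qquad v(y')<\epsilon .
\ee

To see this let $h(z)=\mathrm{Re}\,\frac{y-z_0}{z-z_0}$ and $W=\{h>\frac12,\ |z-z_0|>r'/2\}$. The set $W$ is simply connected and lies in $B(z_0,2r')$. We have $h\le2$ on $W$ and $h(y)=1$. The function $-h$ has the form $\mathrm{Im}\int f^2dz$ with $f$ a multiple of $1/(z-z_0)$. By Lemma \ref{holo}, for large $r$ there is a solution $Y$ with $|H_Y+h|\le0.05$ near $\overline W$. The convention at boundary midpoints changes $H_Y$ by only $O(1/r)$.

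Let $\Lambda$ be the set of interior sites joined to $y$ through interior sites in $W$. If the claim fails, each site of $\partial\Lambda$ either lies on the wired arc, where $v=1$, or has $v\ge\epsilon$, or has $h\le\frac12$. In every case
\[
v+\tfrac\epsilon2(H_Y+0.6)\ge0 .
\]
Up to a constant, the left side is a difference of two functions of the form (\ref{H}). By Lemma \ref{comp} the inequality also holds at $y$. This gives $v(y)\ge0.175\,\epsilon$, a contradiction. The claim is proved.

Now fix a polygonal route in $B(x,5r)$, of a shape independent of $r$, which starts at $x$, goes once around $B(x,2r)$, and crosses itself transversally. Choose it so that any curve following it within $r/10$ contains a loop around $\overline{B(x,r)}$. A move (\ref{move}) gains at least $r'/2$ toward any target more than $r'$ away. So the route can be followed with an absolute number $n_0$ of moves. If $v(x)<7^{-n_0}$, all these moves can be made. We then get a loop in $\Om$ surrounding a point of $\partial\Om$, which is impossible since $\Om$ is simply connected. This proves (\ref{onestep}) with $c=7^{-n_0}$.

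For $1-H$ use a solution with $H_Y$ close to $+h$. \qed

\begin{lem}\label{conv}
Suppose that Dobrushin domains $\Om_N$, scaled by $1/N$, converge in the Carath\'eodory sense to a bounded domain $(O,a,b)$ with $a\neq b$. Let $\Phi$ map $O$ conformally onto the strip $0<\mathrm{Im}\,\Phi<1$, taking the wired arc to $\R$. Then, after a choice of sign for each $N$, the fields of $\sqrt N X_{\Om_N}$ have the limit $\sqrt{\Phi'}$.
\end{lem}

\pr We first show that the field $u$ of $X_\Om$ satisfies
\be\label{interior}
\mathrm{dist}(x,\partial\Om)\,|u(x)|^2\le C
\ee
in every Dobrushin domain. If not, take a sequence of domains in which the maximum of the left side tends to infinity. Suppose it is attained at $x_n$, at distance $d_n$ from the boundary. Since $|X_\Om|\le1$, we have $d_n\to\infty$. On $B(x_n,d_n/2)$ the field $u/|u(x_n)|$ is bounded by $\sqrt2$. By Lemma \ref{holo} a subsequence has a limit $f$ with $f(0)\neq0$, and $H/(d_n|u(x_n)|^2)$ converges to the nonconstant function $\mathrm{Im}\int f^2dz$. This contradicts $0\le H\le1$.

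By (\ref{interior}) and Lemma \ref{holo}, every subsequence of $\sqrt NX_{\Om_N}$ has a further subsequence with a holomorphic limit $f$. Along it $H$ converges to the harmonic function $h=\mathrm{Im}\int f^2dz$, and $0\le h\le1$.

Uniformize by the unit disc, and let $y$ approach an interior point of the wired arc. Every hyperbolic geodesic from $y$ to the free arc contains a unit segment in a fixed compact set. By the Gehring--Hayman theorem \cite[Theorem 4.20]{Pom}, the diameter of a geodesic is at most an absolute constant times that of any curve in the domain with the same ends. So in the scaled domains every curve from $y$ to the free arc has diameter at least some $c>0$ for large $N$, with $c$ independent of $y$. Lemma \ref{beur} gives $h(y)\le C\,\mathrm{dist}(y,\partial O)^\alpha\to0$.

In the same way $h\to1$ on the free arc. So $h=\mathrm{Im}\,\Phi$ and $f^2=\Phi'$. \qed

\subsection{crossings}

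A complex solution $\cX$ of (\ref{propeq}) defines functions $\cS$ and $\cQ$ on vertices and faces, with increments $\cX^2$ and $|\cX|^2$ from a vertex to a neighboring face. These are Chelkak's s-embedding and its origami map. We need a special case of the main theorem of \cite{Mah}.
\begin{quote}
Suppose the images under $\cS$ of the quadrilaterals $(x,f_-,x',f_+)$ tile the plane, with sides bounded away from $0$ and $\infty$ and angles bounded away from $0$ and $\pi$. Suppose $|\cQ(y)-\cQ(y')|\le\frac12|\cS(y)-\cS(y')|$ whenever the right side exceeds a fixed constant. Then each sufficiently large square annulus of aspect ratio $3$ contains an open circuit with probability at least $c>0$, under free boundary conditions. By duality the same holds for dual circuits under wired boundary conditions.
\end{quote}

By Theorem \ref{prop}, a complex combination of the columns of $M$ has the spinor $\cX_j(x)=e^{i\pi j/4}+O(C\de)$. The increments of $\cS$ are then $e^{i\pi j/2}+O(C\de)$. So $\cS$ extends to a piecewise linear map whose derivative is uniformly close to that of the square embedding. Such a map is a bi-Lipschitz homeomorphism of the plane, and the quadrilaterals are nearly squares. The increments of $\cQ$ are $1+O(C\de)$, and their leading parts cancel in pairs along a path. Thus $|\cQ(y)-\cQ(y')|\le C\de|\cS(y)-\cS(y')|+2$, and the theorem applies.

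With monotonicity in the boundary conditions we obtain
\be\label{rsw}
\begin{minipage}{0.84\textwidth}
for all $x$, all large $r$, and any boundary conditions, the annulus $B(x,10r)\setminus B(x,r)$ contains an open circuit around $B(x,r)$ with probability at least $c$, and likewise a dual circuit.
\end{minipage}
\ee

\subsection{proof of Theorem \ref{final}}

(1.) At $\beta_c$, (\ref{rsw}) bounds the probability of an open or dual path from a point to distance $r$ by $Cr^{-c}$. So there is no magnetization for $\beta\le\beta_c$, and the infinite volume state at $\beta_c$ is unique.

For $\beta\ge\beta_c$ let $\pi(\beta)$ be the probability, in the free measure on $B(x,20r)$, of a dual crossing from $B(x,r)$ to $\partial B(x,10r)$. This event can be decided by exploring the dual clusters of a circle with uniformly random radius in $[r,10r]$. Each edge is revealed with probability at most $Cr^{-c}$. By \cite[Theorem 1.1]{DRT}, the variance of an increasing event in an FK measure is at most the sum over edges of the revealment times the covariance of the event with that edge. Applied to the dual model this gives $-\pi'\ge cr^c\,\pi(1-\pi)$. Also $\pi(\beta_c)\le1-c$ by (\ref{rsw}). Hence $\pi(\beta)\le C\exp(-c(\beta-\beta_c)r^c)$.

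For $\beta>\beta_c$ it follows that almost surely only finitely many dual circuits surround the origin. So there is an infinite open cluster and the magnetization is positive.

\medskip
(2.) Given (\ref{rsw}) and Lemma \ref{conv}, we follow \cite{CDHKS}. By the domain Markov property and monotonicity, (\ref{rsw}) implies Condition G2 of \cite{KS}. This says that at any stopping time, an annulus of large fixed aspect ratio has an unforced crossing with probability at most $1/2$. Under this condition \cite{KS} shows that the curves are tight, that every subsequential limit is a Loewner curve with a continuous driving function $W_t$, and that the driving functions converge along with the curves.

Uniformize by the half plane and let $\phi_t$ be the Loewner maps. Stop when $t$ or $|W_t|$ reaches a fixed bound, and take a point $y$ with $\mathrm{Im}\,y$ large. The slit domains seen from $y$ are precompact in the Carath\'eodory topology, so Lemma \ref{conv} holds uniformly over them. Evaluate the field of $\sqrt NX$ at a vertex $x$ nearest to the preimage of $y$, and apply a left inverse of $M(x)\ell^{-1}$. The result is a bounded complex martingale. Up to a fixed nonzero factor and a sign, it is uniformly close to
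\be\label{mart}
\Big(\frac{\phi_t'(y)}{\phi_t(y)-W_t}\Big)^{1/2}=y^{-1/2}\Big(1+\frac{W_t}{2y}+\frac{3W_t^2-16t}{8y^2}+O(y^{-3})\Big).
\ee
For large $N$ the sign cannot jump. Indeed, each step of the exploration is either forced or has two outcomes with probabilities bounded below. So a jump would violate the martingale property.

Thus (\ref{mart}) is a martingale in the limit. Letting $y\to i\infty$ shows that $W_t$ and $W_t^2-\frac{16}3t$ are continuous local martingales. By L\'evy's theorem $W$ is a Brownian motion with variance $16/3$.

\medskip
(3.) Expand the Pfaffian cofactors of $D_\Lambda$ in the $t_e$. All sub-Pfaffians of $V$ have modulus one, and only subgraphs whose odd vertices are $x,y$ contribute. With (\ref{pf}) this bounds each entry of $D_\Lambda^{-1}(x,y)$ by the free boundary correlation of $\sigma_x\sigma_y$. That correlation is at most $C(1+|x-y|)^{-c}$.

If $S'$ is any limit point of $D_\Lambda^{-1}$ as $\Lambda\uparrow\Z^2$, the columns of $S'-S$ therefore solve $Du=0$ and vanish at infinity. Letting the cutoff in (\ref{cauchy}) tend to infinity shows that they vanish identically. So $D_\Lambda^{-1}\to S$.

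Let $D_e=\partial D/\partial t_e$. Differentiating the logarithm of (\ref{pf}) gives, for $e\ne e'$,
\[
\mathrm{Cov}(\sigma_e,\sigma_{e'})=-\tfrac12(1-t_e^2)(1-t_{e'}^2)\,\mathrm{Tr}\,(SD_eSD_{e'}).
\]
The $2\times2$ matrix $M^TD_eM$ is antisymmetric, so it equals $\kappa_eJ$. Evaluating on the vector $v$ in (\ref{dirac}) gives $\kappa_e=\frac12+O(C\de)$. Insert (\ref{asym}), and use $g(-x)=-g(x)$ and $gJg=(\det g)J$. The leading term is
\[
-(1-t_e^2)(1-t_{e'}^2)\,\kappa_e\kappa_{e'}\det g(x-x').
\]
The result now follows from (\ref{g}). \qed

\appendix

\section{the examples}\label{A}

Properties 1 and 2 of Definition \ref{luck} are immediate in each case. For (\ref{wander}) we may assume $R\ge1+r$ and $\|\varphi\|_{C^2}\le1$.

\subsection{quasiperiodic modulations}

We may assume $\kappa'\le2\kappa$, and we put $1+\eta=\kappa'/\kappa$. For $f(x)=F(\theta+x_1\alpha_1+x_2\alpha_2)$ let $\av f=\hat F(0)$ and
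\[
|f|_r=\sum_n|\hat F(n)|\big(1+|n|(1+r)^{-1/\kappa}\big)^{\kappa'}.
\]
The weight is submultiplicative in $n$ and decreasing in $r$. Summing by parts twice shows that convolution with $\varphi_R$ multiplies $\hat F(n)$, $n\neq0$, by at most $C\min\{1,|n|^\kappa/R\}^{1+\eta}$. The product of this factor and the weight at $r+R$ is at most $C|n|^{\kappa'}R^{-1-\eta}$. That is at most $C((1+r)/R)^{1+\eta}$ times the weight at $r$.

\subsection{Sturmian modulations}

Let $\cF_r$ be the functions of the letters within distance $r$, with the supremum norm. We may take $r\geq1$ and $|f|\le1$.

Consider first one sequence, with letters $1_{[0,\alpha)}(\theta+x\alpha\bmod1)$. Then $f(x)=F(\theta+x\alpha)$, where $F$ is a step function on the circle with jumps $c_n$ at the points $n\alpha$, $|n|\le r+1$. We have $|c_n|\le2$ and $\sum c_n=0$. With $\psi(\theta)=\frac12-\{\theta\}$,
\[
F-\textstyle\int F=\sum_nc_n\big(\psi(\cdot-n\alpha)-\psi\big)=\Psi(\cdot+\alpha)-\Psi .
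\]
Here $\Psi$ is a combination of $O(r^2)$ translates of $\psi$ with bounded coefficients. So it has mean zero and variation at most $Cr^2$.

Let $q$ be a continued fraction denominator of $\alpha$. By the Denjoy--Koksma inequality, the average of $\Psi$ over $q$ consecutive points of an orbit is at most $Cr^2/q$. Successive denominators have bounded ratios. The increments of $\Psi$ along the orbit are at most $2$, so the choice $q\asymp r$ gives $|\Psi|\le Cr$.

Now sum by parts, and compare $\Psi$ with its average over $q\asymp\sqrt{rR}$ points. This gives
\[
\Big|R^{-1}\sum_y\varphi(y/R)\big(f(x-y)-\av f\big)\Big|\le\frac CR\Big(\frac{r^2}q+\frac{qr}R\Big)\le C\Big(\frac rR\Big)^{3/2}.
\]
For two sequences write $F-\iint F=(F-\int F\,d\theta_1)+(\int F\,d\theta_1-\iint F)$. Apply the bound along rows to the first term and along columns to the second. Then (\ref{wander}) holds with $\eta=1/2$.

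\subsection{substitution modulations}

Take the same choice of $\cF_r$. For every $n$ the configuration is tiled by $n$-fold images of letters, called supertiles. For a function $v$ on collared letters let $\mathsf Mv$ be its sum over the image of a collared letter. Let $\av v$ be its mean with respect to the letter frequencies. By hypothesis there is $0<\eta<\frac12$ such that $\|\mathsf M^nv\|\le Cq^{(1-\eta)n}\|v\|$ when $\av v=0$.

For a $C^1$ function $\psi$ with bounded support, any $y_0$, and $N\geq1$ we have
\be\label{crude}
\sum_yv(y)\,\psi\big((y_0-y)/N\big)=N^2\av v\textstyle\int\psi+O(N^{3/2})\|v\| .
\ee
To see this, freeze $\psi$ on supertiles of side $\asymp N^{1/2}$. There are $O(N)$ of them, and $v-\av v$ sums to $O(N^{1/2})\|v\|$ on each.

Let $f\in\cF_r$ with $|f|\le1$. Choose the least $n$ with $q^n\ge1+r$ and put $N=R/q^n$. We may assume $N\ge1$. The values of $f$ on an $n$-supertile are determined by its collared type. Define $\av f$ so that the average $v$ of $f-\av f$ over a supertile has $\av v=0$. Expanding $\varphi$ to first order on each supertile gives
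\[
N^2\,\varphi_R*(f-\av f)=\sum_yv(y)\,\varphi\big(\tfrac{y_0-y}N\big)+N^{-1}\sum_yv'(y)\cdot\nabla\varphi\big(\tfrac{y_0-y}N\big)+O(1),
\]
where $v'$ is a bounded function of the collared type. Since $\int\nabla\varphi=0$, the middle term is $O(N^{1/2})$ by (\ref{crude}).

Apply the same expansion to the first sum, using supertiles one level higher. This replaces $(v,N)$ by $(\mathsf Mv,N/q)$ at a cost $O(N^{1/2})\|v\|$. Iterating until $N/q^j\asymp1$, the total is at most
\[
C\sum_{q^j\le N}q^{(1-\eta)j}(N/q^j)^{1/2}\le CN^{1-\eta}.
\]
Division by $N^2$ gives (\ref{wander}).

\end{document}
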